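\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{th 	m}{Theorem}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\bD}{\mathbf D}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\re}{\operatorname{Re}}

\title{Bochner-Riesz means are contractions in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

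\begin{document}

\begin{abstract}
We find the exact $L^p(\R^n)$ norm of the Bochner-Riesz operator in high dimensions. If $p,p'\le n/\log^2n$, then the norm equals one as soon as the order exceeds the critical index by $20\log\log n/\log n$. This margin is optimal apart from the constant $20$, and the range of $p$ is optimal apart from the logarithms. We also prove the full Bochner-Riesz conjecture with a constant that does not depend on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Given $\alpha\ge0$, set $m^\alpha(\xi):=(1-|\xi|^2)_+^\alpha$ for $\xi\in\R^n$, and let $m^\alpha(D)$ be the Fourier multiplier operator with this symbol. The critical index attached to $1\le p\le\infty$ is
\[
\alpha(p):=\max\Big\{n\Big|\frac12-\frac1p\Big|-\frac12,\ 0\Big\}.
\]

\begin{conj}[Bochner-Riesz conjecture]\label{conj}
If $n\ge2$ and $\alpha>\alpha(p)$, then $m^\alpha(D)$ is bounded on $L^p(\R^n)$.
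\end{conj}

For $p\ne2$ the condition on $\alpha$ is necessary, by Herz \cite{Herz} and Fefferman \cite{Fef}. Guo, Oh, Wang, Wu and Zhang \cite{GOWWZ} proved the conjecture for the exponents that polynomial partitioning and the polynomial Wolff axioms had reached in the restriction problem. A recent manuscript of OpenAI \cite{OAI} proves the local smoothing conjecture for the wave equation, which contains all of Conjecture \ref{conj} (see Sogge \cite{Sogge}).

These results say that the operator norm is finite. Since $m^\alpha(0)=1$, the norm is never less than one. Our main result is that in high dimensions this trivial lower bound is the exact value, in almost the whole conjectured range.

\begin{thm}\label{main}
There is an absolute constant $n_0$ such that
\[
\|m^\alpha(D)\|_{L^p(\R^n)\to L^p(\R^n)}=1
\]
whenever
\[
n\ge n_0,\qquad \max\{p,p'\}\le\frac n{\log^2n},\qquad \alpha\ge\alpha(p)+\frac{20\log\log n}{\log n}.
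\]
\end{thm}

For instance, for each fixed $\alpha>0$ the operator is a contraction on $L^{2n/(n-1)}(\R^n)$ for all large $n$, although its kernel changes sign and is not integrable. Without any restriction on $n$, $p$ or the margin, we have the following dimension-free form of Conjecture \ref{conj}.

\begin{thm}\label{free}
There is an absolute constant $C$ such that for all $n\ge2$, $1\le p\le\infty$ and $\alpha>\alpha(p)$,
\[
\|m^\alpha(D)\|_{L^p(\R^n)\to L^p(\R^n)}\le\frac{C\sqrt{1+\alpha}}{\min\{1,\alpha-\alpha(p)\}}.
\]
\end{thm}

Neither hypothesis of Theorem \ref{main} can be relaxed by much.

\begin{prop}\label{sharp}
There are absolute constants $c,C>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item If $p=2n/(n-1)$ and $0<\alpha\le1/4$, then $\|m^\alpha(D)\|_{p\to p}\ge c\,n^{-C\alpha}/\alpha$. In particular the norm tends to infinity with $n$ when $\alpha=\log\log n/(2C\log n)$.
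\item If $p\ge20n$ and $\alpha=\frac{n-1}2+\frac18$, then $\|m^\alpha(D)\|_{p\to p}\ge c\,n^{1/20}$.
\end{enumerate}
\end{prop}

Let us place these statements in the literature. The planar conjecture is due to Carleson and Sj\"olin \cite{CS}, and Carbery and Seeger \cite{CaSe} recently obtained a sharp $L^4(\R^2)$ bound for mollified disc multipliers. In higher dimensions, \cite{GOWWZ} followed the work of Guth, Hickman and Iliopoulou \cite{GHI}. Further ranges came from the method of Wang and Wu \cite{WW}, see for example Moreira \cite{Mor}. The case $n=3$ was settled in \cite{OAI3}, shortly before \cite{OAI}. For an exposition of \cite{OAI} see X.~Wang \cite{XW}, and for square function estimates for the cone in all dimensions see Temur \cite{Tem}. The search for dimension-free bounds goes back to Stein's work on maximal functions, see \cite{SS}. We do not know of an earlier bound of this kind for Bochner-Riesz means near the critical index.

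The proof has two parts. The first is a square function estimate for the Schr\"odinger group with an absolute constant, Theorem \ref{sq}. We extend a weight on $\R^n$ to a quaternionic plurisuperharmonic function on $\R^{3n}$, and show that the weighted mass of a solution extends to a superharmonic function of a time variable in $\R^3$. The use of quaternionic Monge-Amp\`ere potentials to estimate waves is due to \cite{OAI} (see also Ma and Zhu \cite{MZ}), and we claim no novelty for that mechanism. What we need, and prove from the beginning, is a version in which no constant grows with $n$. No statement of \cite{OAI} is used. The linear algebra is from Alesker \cite{Al}, and the potential theory is modelled on Bedford and Taylor \cite{BT1,BT2} and B\l ocki \cite{Bl}. Our arrangement of it was guided by an analogy with Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Ar}.

The second part passes from a bounded norm to norm one. Here a small error in operator norm is of no use. Instead we bound the error in $\int (m^\alpha(D)f)g$ by a small multiple of a deficit, which measures how far $f$ and $g$ are from being extremal for the heat semigroup.

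\begin{remark}
We have not optimized the constant $20$. We do not determine the exact norm in low dimensions, or for $n/\log^2n<p<20n$.
\end{remark}

\noindent{\bf Organization of the paper.} Section \ref{s:red} reduces Theorem \ref{free} to the square function estimate, and the latter to a weighted $L^2$ inequality. The weight is built in Section \ref{s:maj} and the inequality is proved in Section \ref{s:sup}. Section \ref{s:pert} contains the perturbation estimates, which are applied in Section \ref{s:main} to prove Theorem \ref{main}. Proposition \ref{sharp} is proved in the appendix.

\medskip
\noindent{\bf Notations.}

\noindent$\bullet$ The constants $c,C$, and those implicit in $\lesssim$, $\simeq$ and $O(\cdot)$, are absolute. They never depend on $n$, $p$ or $\alpha$.

\noindent$\bullet$ By duality we take $p\ge2$. We write $\sigma:=1-2/p$, $\beta:=n\sigma/2$ and $p_n:=2n/(n-1)$. Thus $\alpha(p)=(\beta-\frac12)_+$, and $\sigma=1/n$ when $p=p_n$.

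\noindent$\bullet$ We set $L:=-\Delta/2$. For $s>0$ the kernel of $e^{-sL}$ is the Gaussian density $\gamma_s$ of covariance $sI$.

\noindent$\bullet$ When $z$ and $t$ appear together, $z=1+it$.

\section{Reduction to a weighted estimate}\label{s:red}

\subsection{The heat semigroup at complex times}
For $\re z>0$ the kernel of $e^{-zL}$ has modulus
\begin{equation}\label{kernel}
(|z|/\re z)^{n/2}\,\gamma_{|z|^2/\re z}.
\end{equation}
We also use the classical sector of contractivity \cite{Wei,LP}:
\begin{equation}\label{sector}
\|e^{-zL}\|_{p\to p}\le1\quad\text{if }\ \re z\ge\sigma|z|.
\end{equation}
Let $\alpha>0$, $a:=\alpha+1$ and $m(\lambda):=(1-\lambda/a)_+^\alpha$. The operator $m(L)$ is a dilate of $m^\alpha(D)$, so it has the same norm. Laplace inversion on the line $a+i\R$ gives
\begin{equation}\label{subord}
m(L)=\int_\R\kappa(t)e^{-zL}\,dt,\qquad \kappa(t):=c_ae^{iat}z^{-a},\qquad c_a:=\frac{\Gamma(a)e^aa^{1-a}}{2\pi}\simeq\sqrt a.
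\end{equation}
In particular $\int\kappa=m(0)=1$. Define
\[
\cS_{p,R}f:=\Big(\int_{|t|\le R}|e^{-zL}f|^2\,|z|^{-1-2\alpha(p)}\,dt\Big)^{1/2}.
\]

\begin{thm}\label{sq}
For $n\ge2$, $2\le p\le\infty$ and $R\ge2$, we have $\|\cS_{p,R}f\|_p\lesssim(\log R)^{1/2}\|f\|_p$.
\end{thm}

Theorem \ref{free} follows at once. Put $\epsilon=\min\{1,\alpha-\alpha(p)\}$ and $R_l=e^{l/\epsilon}$. By \eqref{subord} and Cauchy-Schwarz,
\[
|m(L)f|^2\lesssim\frac a\epsilon\int|e^{-zL}f|^2|z|^{-1-2\alpha(p)-\epsilon}dt\lesssim\frac a\epsilon\sum_{l\ge1}e^{-l}(\cS_{p,R_l}f)^2,
\]
and the $L^{p/2}$ norm of the right side is $O(a\epsilon^{-2}\|f\|_p^2)$.

\subsection{Reduction to the critical exponent}
Theorem \ref{sq} is trivial for $p=2$. By analytic interpolation it suffices to treat $p=p_n$ and $p=\infty$. We start with $p=\infty$. Let $|f|\le1$, and let $h(\varrho)$ be the mean of $f$ on the sphere $|x|^2=2\varrho$. Then
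\[
|z|^{-n/2}|e^{-zL}f(0)|=\Big|\int_0^\infty k_t(\varrho)h(\varrho)\frac{d\varrho}\varrho\Big|,\qquad k_t(\varrho):=\frac{\varrho^{n/2}e^{-\varrho/z}}{|z|^n\Gamma(n/2)}.
\]
In $L^2(d\varrho/\varrho)$ we have
\[
|\langle k_t,k_{t'}\rangle|=\frac{\Gamma(n)}{\Gamma(n/2)^2}\,|2+i(t-t')|^{-n}\lesssim\sqrt n\,\Big(1+\frac{(t-t')^2}4\Big)^{-n/2},
\]
which has integral $O(1)$ in $t'$. By Schur's test, the part of $h$ on $[n/R,nR^3]$ contributes $O(\log R)$ to $\cS_{\infty,R}f(0)^2$. Next, $|k_t|\,d\varrho/\varrho$ is the law of $|z|^2$ times a Gamma variable of shape $n/2$. For $|t|\le R$ it gives mass $O(1/R)$ to the complement of this interval. So the rest of $h$ contributes $O(1)$, and the case $p=\infty$ is done.

The case $p=p_n$ will come from the following proposition. Here $C_0$ is a large absolute constant.

\begin{prop}\label{weighted}
Let $0<\eta\le n^{-C_0}$, and let $W\ge0$ be bounded with compact support in $\R^n$. There is a bounded function $w_0\ge0$ with $\|w_0\|_{L^n(B(0,1/(10\eta)))}\lesssim\|W\|_n$ such that for all $f\in L^2$,
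\[
\int_{|t|\le1/\eta}\int|e^{-zL}f|^2\,W\,dx\,\frac{dt}{|z|}\lesssim\log(1/\eta)\int|f|^2w_0.
\]
\end{prop}

Assume it for now, and take $\eta=(nR)^{-C_0}$ and $r=1/(10\eta)$. Since $(p_n/2)'=n$, duality gives Theorem \ref{sq} at $p_n$ for every $f$ supported in a ball of radius $r$. To remove this restriction, truncate the kernels of $e^{-zL}$ to $|x|\le\rho:=4nR^2$. By \eqref{kernel}, the discarded part has $L^1$ norm at most $(4R)^{n/2}e^{-n^2R^2}\le1$, so its contribution is acceptable by Minkowski's inequality. The truncated square function $\cS'$ therefore satisfies
\[
\int_{B(x_0,r-\rho)}(\cS'f)^{p_n}\lesssim(\log nR)^{p_n/2}\int_{B(x_0,r)}|f|^{p_n}
\]
for all $f$ and $x_0$. We integrate in $x_0$, and note that $(r/(r-\rho))^n\le e$ because $r\ge(n+1)\rho$. This proves the theorem with $\log nR$ in place of $\log R$, which is enough if $R\ge n/2$. If $R\le n/2$, then $|z|\le n=1/\sigma$, and we use \eqref{sector} and Minkowski's inequality instead.

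\section{Finding a majorant}\label{s:maj}

\subsection{Quaternionic Hessians}
Let $\mathbb H$ be the quaternions, with units $i,\bj,\bk$ and $i\bj=\bk$, so that $\C\subset\mathbb H$. Points of $\V:=(\R^n)^3$ are written $X=(x,x',x'')=(x,X^\perp)$. For real $u$ on $\V$ put
\[
\bD_\mu:=\partial_{x_\mu}+i\partial_{x'_\mu}+\bj\partial_{x''_\mu},\qquad
\cH u:=(\overline{\bD}_\mu\bD_\nu u)_{\mu,\nu=1}^n,\qquad \cH u[q]:=q^*(\cH u)q\quad(q\in\mathbb H^n).
\]
A real covector on $\V$ is thereby identified with a row $\xi\in\mathbb H^n$, and the symbol of $\cH$ is the rank one matrix $\xi^*\xi$. Hence $u\mapsto\cH u[q]$ is a sum of squares of four constant vector fields, whose squared lengths add up to $3|q|^2$. Moreover $\operatorname{tr}\cH u=\Delta u$, and
\[
\cH(\chi(u))[q]=\chi'(u)\cH u[q]+\chi''(u)\Big|\sum_\mu(\bD_\mu u)q_\mu\Big|^2.
\]
We call $u$ \emph{plurisubharmonic} (psh) if $\cH u\ge0$ in the sense of distributions. For example, $-(s+|X|^2)^{-1/2}$ is psh for $s\ge0$. Regularized maxima of psh functions are psh. The class is preserved by the \emph{rotations}
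\[
(x',x'')\mapsto(x'\cos\theta-x''\sin\theta,\ x'\sin\theta+x''\cos\theta),
\]
which conjugate every $\bD_\mu$ by the same unit quaternion.

We write $\det$ for the Moore determinant of a quaternionic Hermitian matrix, and $\det(A_1,\dots,A_n)$ for its polarization. We use the following facts \cite[Section 1]{Al}: $\det A$ is the product of the eigenvalues; $\det(M^*AM)=\det A\,\det(M^*M)$; and $\det(A_1,\dots,A_n)\ge0$ when all $A_l\ge0$.

\begin{lem}\label{div}
Let $u_2,\dots,u_n$ be psh and locally $C^{1,1}$, and set $\cL h:=\det(\cH h,\cH u_2,\dots,\cH u_n)$. Then $\cL h=\operatorname{div}(\mathbf a\nabla h)$ for $h\in C^{1,1}_{\rm loc}$, where $\mathbf a$ is a locally bounded, nonnegative, divergence-free symmetric matrix field. If $\{h>0\}$ is bounded, then $\int_{\{h>0\}}\cL h\le0$.
\end{lem}

\begin{proof}
We have $\cL h=\operatorname{tr}(\mathbf a\nabla^2h)$, where $\mathbf a(\xi,\xi)=\det(\xi^*\xi,\cH u_2,\dots,\cH u_n)\ge0$. If $M$ has rows $\xi_1,\dots,\xi_n$, then
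\[
\det(\xi_1^*\xi_1,\dots,\xi_n^*\xi_n)=\det(M^*M)/n!.
\]
This does not change when $\xi_1$ is replaced by $-\xi_1-\dots-\xi_n$. By the Fourier transform, $\int u_0\det(\cH u_1,\dots,\cH u_n)$ is thus symmetric in $u_0,u_1$, for arbitrary test functions $u_l$. So $\cL$ is formally self-adjoint, that is, $\operatorname{div}\mathbf a=0$. This extends to $C^{1,1}$ data by mollification. Finally, $\int\min\{h_+/\delta,1\}\,\cL h\le0$ by integration by parts, and we let $\delta\to0$.
\end{proof}

\subsection{Envelopes}

\begin{lem}\label{env}
Let $\phi\in C^2(\V)$ have bounded first and second derivatives, and suppose that $-M(1+|X|^2)^{-1/2}\le\phi\le0$ for some $M$. There is a psh function $u\in C^{1,1}(\V)$, with $u\le\phi$ and $u\to0$ at infinity, such that at almost every point either $\det\cH u=0$ or $\cH u\le\cH\phi$.
\end{lem}

\begin{proof}
Let $u$ be the supremum of the family $\mathcal F$ of smooth psh functions below $\phi$. Then $u\ge-M(1+|X|^2)^{-1/2}$. If $u_1,u_2\in\mathcal F$, then $\mathcal F$ also contains
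\[
u_1(\cdot+Y)-\|\nabla\phi\|_\infty|Y|\quad\text{and}\quad\tfrac12\big(u_1(\cdot+Y)+u_2(\cdot-Y)\big)-\|\nabla^2\phi\|_\infty|Y|^2.
\]
So $u$ is Lipschitz and semiconcave. Taking regularized maxima shows that $u$ is a locally uniform limit of members of $\mathcal F$, hence psh. A semiconcave function with $\Delta u\ge0$ is $C^{1,1}$.

Let $u$ have a second order Taylor polynomial $Q$ at $X_0$. If $u(X_0)=\phi(X_0)$, then $\cH Q\le\cH\phi(X_0)$. Suppose that $u(X_0)<\phi(X_0)$ and that $\cH Q$ is positive definite. For small $\delta$, and then small $r$, the function $Q+\delta(r^2/2-|X-X_0|^2)$ is psh, is less than $\phi$ on $\overline{B(X_0,r)}$, and is less than $u$ on the boundary sphere. We glue it, by a regularized maximum, to a member of $\mathcal F$ that exceeds it on this sphere. The result is a member of $\mathcal F$ that exceeds $u$ at $X_0$, which is impossible.
\end{proof}

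\begin{lem}\label{cap}
Let $u\le0$ be psh and $C^{1,1}$, with $u\to0$ at infinity. Let $v$ be smooth and psh, with $-1\le v\le0$. Then
\[
\int|u|^n\det\cH v\le n2^n\int\det\cH u.
\]
\end{lem}

\begin{proof}
Let $\cL h=\det(\cH h,\cH u,\dots,\cH u)$. For $\lambda>0$ put $h_\lambda=|u|-\lambda+\lambda v$. Then $\cH h_\lambda=\lambda\cH v-\cH u$ and
\[
\{|u|>2\lambda\}\subset\{h_\lambda>0\}\subset\{|u|>\lambda\}.
\]
By Lemma \ref{div}, replacing one entry $\lambda\cH v$ of a mixed determinant by $\cH u$ does not decrease its integral over $\{h_\lambda>0\}$. Doing so $n-1$ times gives
\[
\lambda^{n-1}\int_{\{|u|>2\lambda\}}\det\cH v\le\int_{\{|u|>\lambda\}}\cL v.
\]
Integration in $\lambda$ yields $\int|u|^n\det\cH v\le n2^n\int|u|\,\cL v$. Now let $\chi$ be smooth and convex, with $\chi=0$ near $0$ and $0\le\chi'\le1$. Then $\cL\chi(-u)\ge-\det\cH u$, so
\[
\int\chi(-u)\,\cL v=\int v\,\cL\chi(-u)\le\int\det\cH u.
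\]
It remains to let $\chi(s)$ increase to $s$.
\end{proof}

Repeated integration by parts, as in \cite{Bl}, would give $n!$ in place of $n2^n$. That would cost a power of $n$ in Theorem \ref{sq}, which the proof of Theorem \ref{main} cannot afford.

\subsection{The majorant}

\begin{prop}\label{maj}
Let $0<\eta\le n^{-C_0}$ and $\Lambda:=\eta^{-1/4}/7$. Let $W_1\in C^2(\R^n)$ be positive, with exponential decay and $|\nabla W_1|+\|\nabla^2W_1\|\le\Lambda W_1$. There is a bounded, rotation invariant $w\in C^{1,1}(\V)$ such that $w\ge0$, $-w$ is psh, and
\[
w(X)\ge W_1(x)/8\ \text{ for }|X^\perp|\le n\eta,\qquad \|w(\cdot,0)\|_{L^n(B(0,1/(10\eta)))}\le200\|W_1\|_n.
\]
\end{prop}

\begin{proof}
Put $N=\log(1/\eta)$, $\varrho=\eta^2+|X^\perp|^2$ and $v_0=N^{-1}\log\varrho\ge-2$. The eigenvalues of $N\cH v_0$ are $4/\varrho$, repeated $n-1$ times, and $4\eta^2/\varrho^2$. Hence $\det\cH v_0\,dX^\perp$ is a constant multiple of the probability measure $\nu$ on $\R^{2n}$ with density proportional to $\varrho^{-n-1}$. Note that
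\[
\nu\{|X^\perp|\le n\eta\}=\Big(\frac{n^2}{1+n^2}\Big)^n\ge\frac12.
\]

Our obstacle is $\phi:=-W_1(x)(-3-2v_0)_+^3$. It vanishes for $\varrho\ge\eta^{3/2}$. For $|X^\perp|\le2n\eta$ we have $v_0\le-7/4$, and so $\phi\le-W_1/8$. The function $s\mapsto-(-3-2s)_+^3$ is concave on $[-2,\infty)$, with derivative in $[0,6]$. Also $|\nabla v_0|\le2N^{-1}\varrho^{-1/2}$. Thus on the support of $\phi$,
\[
\cH\phi\le6W_1\cH v_0+\Lambda W_1\big(24N^{-1}\varrho^{-1/2}+3\big)I.
\]
On this support $N^{-1}\varrho^{-1/2}\ge1$ and $\cH v_0\ge4\eta^{-1/4}N^{-1}\varrho^{-1/2}I$. Consequently $\cH\phi\le7W_1\cH v_0$, and the function $u$ of Lemma \ref{env} satisfies
\begin{equation}\label{mass}
\det\cH u\le7^nW_1^n\det\cH v_0\quad\text{almost everywhere.}
\end{equation}

Let $v_1=-1/(\eta|X|)$. We have $v_0-5\ge v_1+1$ for $|X|\le1/(8\eta)$, and $v_1\ge(v_0-5)+1$ for $1/\eta\le|X|\le2/\eta$. Define $7v$ to be a regularized maximum of $v_0-5$ and $v_1$ on $|X|\le2/\eta$, and to be $v_1$ outside. Then $v$ is smooth and psh, $-1\le v\le0$, and $\cH v=\cH v_0/7$ for $|X|\le1/(8\eta)$. We insert $v$ and \eqref{mass} into Lemma \ref{cap}. The normalizing constant of $\nu$ cancels, and we get
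\[
\int_{|x|\le1/(10\eta)}\int_{|Y|\le n\eta}|u(x,Y)|^n\,d\nu(Y)\,dx\le n\,98^n\|W_1\|_n^n.
\]
Let $\nu'$ be $\nu$ conditioned on $|Y|\le n\eta$. Take $w$ to be the average of $\int|u(x,X^\perp+Y)|\,d\nu'(Y)$ over all rotations. The $L^n$ bound follows from Jensen's inequality and $(2n)^{1/n}\le2$. The other properties are clear.
\end{proof}

\section{The superharmonicity property}\label{s:sup}

Let $\hat f\in C_c^\infty(\R^n)$. The function $F(\zeta,\tau):=(e^{i\tau L}f)(\zeta)$ is entire on $\C^{n+1}$, and $F_\tau=-\frac i2\sum_\mu F_{\mu\mu}$, where $F_\mu=\partial F/\partial\zeta_\mu$. We evaluate it at $\zeta=x+ix'$ and $\tau=t+iy$, with $y>0$. Set
\[
\Gamma:=(\pi y)^{-n}e^{-|X^\perp|^2/y},\qquad \omega_\mu:=\frac{x'_\mu+\bk x''_\mu}y,\qquad q_\mu:=\frac12\big(\overline{iF_\mu}+\omega_\mu\bar F\big).
\]
The function $\Gamma^{1/2}F$ is Schwartz in $X$, locally uniformly in $(t,y)$, which justifies the integrations by parts below.

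\begin{lem}\label{ident}
Let $w\in C^{1,1}(\V)$ be bounded and rotation invariant, and put $G(t,y):=\int_\V w\,\Gamma|F|^2\,dX$. Then
\[
G_{tt}+G_{yy}+\frac{G_y}y=\int_\V\Gamma\,\cH w[q]\,dX.
\]
\end{lem}

\begin{proof}
Let $\Omega=\sum_\mu(x''_\mu\partial_{x'_\mu}-x'_\mu\partial_{x''_\mu})$, so that $\Omega w=\Omega\Gamma=0$. Put $\bD_0=\partial_t+i\partial_y+y^{-1}\bj\Omega$. The units in $\bD_0,\bD_\mu$ always multiply from the left. We claim that for every entire function $A(\zeta,\tau)$,
\begin{equation}\label{cons1}
\bD_0(\Gamma\bar FA)+\sum_\mu\bD_\mu(\Gamma q_\mu A)=0.
\end{equation}
Write $\omega_\mu=\omega'_\mu+\bk\omega''_\mu$ with $\omega'_\mu,\omega''_\mu$ real. We use
\[
\bD_\mu\Gamma=-2\omega_\mu i\,\Gamma,\qquad \bD_\mu\omega_\mu=2i/y,\qquad \omega_\mu i\omega_\mu=|\omega_\mu|^2i,\qquad \bD_\mu\bk=\bk\overline\bD_\mu.
\]
For entire $A,B$ we also have $\bD_\mu(A\bar B)=2A\bar B_\mu$ and $\overline\bD_\mu(A\bar B)=2A_\mu\bar B$. With summation over $\mu$, these give
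\begin{align*}
\Gamma^{-1}(\partial_t+i\partial_y)(\Gamma A\bar F)&=2A\bar F_\tau+i(|\omega|^2-n/y)A\bar F,\\
\Gamma^{-1}y^{-1}\bj\,\Omega(\Gamma A\bar F)&=\bk\omega''_\mu(A\bar F_\mu-A_\mu\bar F),\\
\tfrac12\Gamma^{-1}\bD_\mu(\Gamma A\,\overline{iF_\mu})&=-2A\bar F_\tau-\omega_\mu A\bar F_\mu,\\
\tfrac12\Gamma^{-1}\bD_\mu(\Gamma\omega_\mu A\bar F)&=-i(|\omega|^2-n/y)A\bar F+\omega'_\mu A\bar F_\mu+\bk\omega''_\mu A_\mu\bar F.
\end{align*}
The third line uses the equation for $F$. The four lines add up to zero, which is \eqref{cons1}.

Let $J_\nu:=\Gamma q_\nu F=J^0_\nu+iJ^1_\nu+\bk J^3_\nu$; there is no $\bj$ component. Since $\bar q_\nu=\frac12(iF_\nu+F\bar\omega_\nu)$, we can apply \eqref{cons1} with $A=iF_\nu$ and with $A=F$. Only the derivatives falling on $\bar\omega_\nu$ survive. As $\partial_y\bar\omega_\nu=-\bar\omega_\nu/y$ and $\Omega\bar\omega_\nu=\bk\bar\omega_\nu$, we have $\bD_0\bar\omega_\nu=0$. Hence
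\begin{equation}\label{cons2}
\bD_0\bar J_\nu+\sum_\mu\bD_\mu(\Gamma q_\mu\bar q_\nu)=\frac{iJ_\nu-\bj J_\nu\bk}{2y}=-\frac{J^1_\nu}y.
\end{equation}

Integrating \eqref{cons1} with $A=F$ against $w$ gives $G_t+iG_y=\sum_\nu\int(\bD_\nu w)J_\nu$. Its $i$ component reads
\begin{equation}\label{Gy}
G_y=\sum_\nu\int\big(J^1_\nu\,\partial_{x_\nu}w+J^0_\nu\,\partial_{x'_\nu}w+J^3_\nu\,\partial_{x''_\nu}w\big).
\end{equation}
We conjugate the formula for $G_t+iG_y$, apply $\partial_t+i\partial_y$, and use \eqref{cons2}. This yields
\[
G_{tt}+G_{yy}=-\re\sum_\nu\int\Big(\sum_\mu\bD_\mu(\Gamma q_\mu\bar q_\nu)+\frac{\bj\,\Omega\bar J_\nu}y+\frac{J^1_\nu}y\Big)\overline\bD_\nu w.
\]
We integrate by parts in the first two terms. The real part of a product is invariant under cyclic permutations, so the first term gives $\int\Gamma\,\cH w[q]$. For the second we use $\Omega\overline\bD_\nu w=-i\partial_{x''_\nu}w+\bj\partial_{x'_\nu}w$, which implies
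\[
\re\big(\bj\bar J_\nu\,\Omega\overline\bD_\nu w\big)=-J^0_\nu\,\partial_{x'_\nu}w-J^3_\nu\,\partial_{x''_\nu}w.
\]
By \eqref{Gy}, the second and third terms add up to $-G_y/y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weighted}]
We may assume $W\not\equiv0$ and, by density, $\hat f\in C_c^\infty$. Set $y_0=\eta^2/2$ and $k=\gamma_{1-y_0}+k_1$, where $k_1$ is the probability density proportional to $\exp(-\sqrt{1+|x|^2})$. We have $k_1\gtrsim n^{-n}e^{-|x|}$, and hence $|x|^2\gamma_{1-y_0}\lesssim k_1$ for $|x|\ge10n$. It follows that $|\nabla k|+\|\nabla^2k\|\lesssim n^2k$. So Proposition \ref{maj} applies to $W_1:=k*W$, and $\|W_1\|_n\le2\|W\|_n$. Let $w$ be the resulting function, and take $w_0=w(\cdot,0)$.

Regard $G$ as a function of $T\in\R^3$, with $t$ the first coordinate and $y$ the distance to the $t$ axis. It is nonnegative and extends continuously to the axis, with $G(0)=\int|f|^2w_0$. By Lemma \ref{ident} it is superharmonic off the axis. A line is polar, so $G$ is superharmonic on $\R^3$. The Riesz decomposition theorem \cite{AG} gives
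\[
G(T)=G_\infty+\int|T-T'|^{-1}\,d\mu(T'),\qquad G_\infty\ge0,\quad\mu\ge0.
\]
For $T=(t,y_0e^{i\theta})$ and any $T'$, we have
\[
\int_{|t|\le1/\eta}\int_0^{2\pi}\frac{d\theta}{|T-T'|}\,\frac{dt}{|z|}\lesssim\frac{\log(1/\eta)}{|T'|}.
\]
This is clear for the part where $|T-T'|\ge|T'|/2$. On the other part $|z|\ge|T|\ge|T'|/2$, and the integral of $|T-T'|^{-1}\,d\theta\,dt$ is $O(\log(1/\eta))$. Therefore
\begin{equation}\label{wire}
\int_{|t|\le1/\eta}G(t,y_0)\frac{dt}{|z|}\lesssim\log(1/\eta)\int|f|^2w_0.
\end{equation}

It remains to bound $G(t,y_0)$ from below. Let $h,x',x''$ be independent with density $\gamma_{y_0/2}$. Translating $x$ by $h$, we have
\[
G(t,y_0)=\E\int w(x+h,x',x'')\,|F(x+h+ix',t+iy_0)|^2\,dx.
\]
The event $|h+ix'|^2+|x''|^2\le n^2\eta^2$ has probability at least $1/2$. On it,
\[
w(x+h,x',x'')\ge e^{-\Lambda n\eta}W_1(x)/8\ge W_1(x)/16.
\]
The event and the law of $h+ix'$ are invariant under multiplication of $h+ix'$ by $e^{i\theta}$. So the sub-mean value inequality, followed by Jensen's inequality for $\gamma_{1-y_0}$, gives
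\[
32\,G(t,y_0)\ge\int W_1|e^{-(y_0-it)L}f|^2\ge\int W|e^{-(1-it)L}f|^2.
\]
Together with \eqref{wire}, this proves the proposition.
\end{proof}

Theorems \ref{sq} and \ref{free} are now established.

\section{Perturbation estimates}\label{s:pert}

\subsection{Two operator bounds}
Let $R\ge1$ and $\epsilon=\alpha-\alpha(p)>0$. If $|b(t)|\lesssim|\kappa(t)|$, then Cauchy-Schwarz and Theorem \ref{sq} give
\begin{equation}\label{dyadic}
\Big\|\int_{R<|t|\le2R}b(t)e^{-zL}dt\Big\|_{p\to p}\lesssim\sqrt a\,R^{-\epsilon}\log2R,\qquad \int_{R<|t|\le2R}|b|\lesssim\sqrt a\,R^{-\alpha}.
\end{equation}
For large $\beta$ we also need an exponential gain over the bound $|z|^\beta$ that comes from Riesz-Thorin interpolation.

\begin{lem}\label{gain}
Let $2<p<\infty$ and $|t|\ge t_0:=1/(2\sqrt p)$. Then
\[
\max\{1,\|e^{-zL}\|_{p\to p}\}\le e^{-\beta/(10p)}|z|^\beta.
\]
\end{lem}

\begin{proof}
We have $\log|z|\ge1/(10p)$, so by \eqref{sector} we may assume $|z|>1/\sigma$. If $|z|\le\sqrt2$, we interpolate between $L^\infty$ and the exponent for which $1-2/p=1/|z|$. By \eqref{kernel} and \eqref{sector}, the norm is at most $|z|^{n\vartheta/2}$ with $\vartheta=\sigma-(1-\sigma)/(|z|-1)$. This is at most $e^{-\beta/p}|z|^\beta$.

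If $|z|\ge\sqrt2$, take $t>0$ by symmetry, and define $\varphi\in(0,\pi/4]$ by $\sin\varphi=1/|z|$. Then $\varphi/\sigma<\pi/2$. We apply analytic interpolation to the times $i|z|e^{-i\varphi\theta/\sigma}$, $0\le\re\theta\le1$, which equal $z$ at $\theta=\sigma$. The operators are unitary for $\re\theta=0$, and have $L^\infty$ norm $\sin(\varphi/\sigma)^{-n/2}$ for $\re\theta=1$. So the norm on $L^p$ is at most $\sin(\varphi/\sigma)^{-\beta}$. Finally,
\[
\sin(\varphi/\sigma)\ge\sin\big((1+1/p)\varphi\big)\ge\big(1+1/(3p)\big)\sin\varphi.\qedhere
\]
\end{proof}

\subsection{The deficit}
From now on $2\le p<\infty$. Fix simple functions $\phi,\psi$ of compact support, with $\|\phi\|_2=\|\psi\|_2=1$. For complex $|s|<1$ put
\[
f_s:=\phi|\phi|^{-s},\qquad g_s:=\bar\psi|\psi|^s.
\]
Then $\|f_\sigma\|_p=\|g_\sigma\|_{p'}=1$, and such pairs are dense in the product of the two unit spheres.

Let $P:=(1+L)^{-1}$. It is convolution with the law of a symmetric random vector $h$. We write $\delta\phi:=\phi(x+h)-\phi(x)$, and take norms of such expressions in $x$ and $h$ jointly. Define
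\[
\cE(\phi):=\langle(1-P)\phi,\phi\rangle=\tfrac12\|\delta\phi\|_2^2,\qquad \cD:=\cE(\phi)+\cE(\psi)+\|\phi-\psi\|_2^2.
\]

\begin{lem}\label{elem}
\begin{enumerate}
\item If $0<\theta\le1$ and $0\le M(\lambda)\le e^{-\theta\lambda}$, then $1-\re\langle M(L)\phi,\psi\rangle\ge\theta\cD/6$.
\item We have $1-\re\int f_\sigma g_\sigma\ge\max\{\frac1{2p},\frac12-2\sigma\}\,\|\phi-\psi\|_2^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Call the left side $Q$, and let $A(\phi)=\langle(1-M(L))\phi,\phi\rangle$. Since $1-M(\lambda)\ge\theta\lambda/(1+\lambda)$, we have $A\ge\theta\cE$. Also
\[
2Q=A(\phi)+A(\psi)+\langle M(L)(\phi-\psi),\phi-\psi\rangle.
\]
Hence $\cE(\phi)+\cE(\psi)\le2Q/\theta$. As $A(\phi-\psi)\le2A(\phi)+2A(\psi)$, also $\|\phi-\psi\|_2^2\le4Q$.

(2) At a given point let $A=|\phi|$, $B=|\psi|$ and $\Pi=A^{1-\sigma}B^{1+\sigma}$, and let $\vartheta$ be the cosine of the angle between $\phi$ and $\psi$. The left side is the integral of $Y:=A^2/p+B^2/p'-\vartheta\Pi$, and
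\[
Y-|\phi-\psi|^2/p=\sigma B^2+\vartheta\big((1-\sigma)AB-\Pi\big).
\]
The weighted arithmetic-geometric mean inequality gives
\[
(1+\sigma)AB-\sigma A^2\le\Pi\le(1-\sigma)AB+\sigma B^2.
\]
If $\vartheta\ge0$, it follows that $Y\ge|\phi-\psi|^2/p$. If $\vartheta<0$, then $A\le|\phi-\psi|$, and so $Y\ge(1/p-\sigma)|\phi-\psi|^2$. In this case also $Y\ge(A^2+B^2)/p\ge|\phi-\psi|^2/(2p)$.
\end{proof}

For a convolution operator $S$, set
\[
\cB(S,s):=\int\big((1-P)Sf_s\big)g_s=\frac12\,\E\int(S\,\delta f_s)\,\delta g_s.
\]
This is holomorphic in $s$. The next lemma is the main step towards an exact constant.

\begin{lem}\label{pert}
Let $n\ge3$ and $1\le\rho\le R$. Let $S=\int e^{-zL}d\mu(z)$, where $\mu$ is a finite complex measure on the part of $[0,1]\cup(1+i\R)$ where $|z|\le R$. If $|s|<1$ and $|\re s|=\sigma$, then
\[
|\cB(S,s)|\lesssim(n^3\rho)^\sigma\Big(\|S\|_{p\to p}+\|\mu\|\,(R/\rho)^{\beta+2}\Big)\cD.
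\]
\end{lem}

\begin{proof}
The kernel of $S$ is even, so replacing $(\phi,\psi,s)$ by $(\bar\psi,\bar\phi,-s)$ changes neither $\cB$ nor $\cD$. We may therefore assume $\re s=\sigma$.

\emph{Step 1. A slowly varying amplitude.} Let $\ell=n^2\rho$, and let $k$ be the probability density proportional to $(1+|x|/\ell)^{-n-3}$. Each of its coordinates has variance $(n+1)\ell^2/2$. Put $V:=(k*|\psi|^2)^{1/2}$. By Minkowski's inequality and Plancherel's theorem,
\[
\|V-|\psi|\|_2^2\le\int\|\psi(\cdot-x)-\psi\|_2^2\,k(x)\,dx\lesssim n\ell^2\cE(\psi).
\]
Let $M_\phi=\max\{|\phi(x)|,|\phi(x+h)|\}$, and define $M_\psi$ in the same way. The triangle inequality gives
\begin{equation}\label{amp}
\|V-M_\phi\|_2+\|V-M_\psi\|_2\lesssim n^3\rho\,\cD^{1/2}.
\end{equation}

\emph{Step 2. Splitting.} We have the pointwise bounds
\[
|\delta f_s|\lesssim|\delta\phi|M_\phi^{-\sigma}\lesssim|\delta\phi|^{1-\sigma},\qquad |\delta g_s|\lesssim|\delta\psi|M_\psi^\sigma\le|\delta\psi|\big(V^\sigma+|V-M_\psi|^\sigma\big).
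\]
The first gives $\|\delta f_s\|_p\lesssim\cD^{1/p}$. Using $V^\sigma\le M_\phi^\sigma+|V-M_\phi|^\sigma$, H\"older's inequality and \eqref{amp}, we also get
\[
\|V^\sigma\delta f_s\|_2\lesssim\cD^{1/2}+\|V-M_\phi\|_2^\sigma\|\delta f_s\|_p\lesssim(n^3\rho)^\sigma\cD^{1/2}.
\]
The second pointwise bound lets us write $\delta g_s=g'+g''$, with
\[
\|V^{-\sigma}g'\|_2\lesssim\cD^{1/2},\qquad\|g''\|_{p'}\lesssim\|\delta\psi\|_2\|V-M_\psi\|_2^\sigma\lesssim(n^3\rho)^\sigma\cD^{1/p'}.
\]
Hence
\[
|\cB(S,s)|\lesssim(n^3\rho)^\sigma\big(\|S\|_{p\to p}+\|V^\sigma SV^{-\sigma}\|_{2\to2}\big)\cD.
\]

\emph{Step 3. The weighted bound.} Let $U=\sigma\log V$ and $b=(n+3)\sigma/2\le\min\{n,\beta+2\}$. By the form of $k$,
\[
|U(x)-U(x_1)|\le b\log\Big(1+\frac{|x-x_1|}\ell\Big)\le b\log\Big(1+\frac{nR}\ell\Big)+\frac{|x-x_1|}R.
\]
So $\tilde U(x):=\sup_{x_1}(U(x_1)-|x-x_1|/R)$ is $1/R$-Lipschitz and bounded above, and
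\[
1\le e^{\tilde U-U}\le\Big(1+\frac R{n\rho}\Big)^b\le e\,(R/\rho)^{\beta+2}.
\]
We finish with the Davies-Gaffney argument \cite{Dav}. For $u_r=e^{-rzL}u_0$ and $z\neq0$,
\[
\frac d{dr}\int|u_r|^2e^{2\tilde U}\le\int\Big(-\re z\,|\nabla u_r|^2+\frac{2|z|}R|u_r||\nabla u_r|\Big)e^{2\tilde U}\le\frac{|z|^2}{R^2\re z}\int|u_r|^2e^{2\tilde U}.
\]
On the support of $\mu$ we have $|z|^2\le R^2\re z$. Thus $\|e^{\tilde U}e^{-zL}e^{-\tilde U}\|_{2\to2}\le\sqrt e$, and $\|V^\sigma SV^{-\sigma}\|_{2\to2}\lesssim\|\mu\|(R/\rho)^{\beta+2}$.
\end{proof}

\subsection{Factoring out $1-P$}
For $\kappa_*\in L^1(\R)$, let $K_*(t)=\int_t^\infty\kappa_*$ if $t>0$, and $K_*(t)=-\int_{-\infty}^t\kappa_*$ if $t<0$. Suppose that $K_*\in L^1$. Integration by parts gives
\[
\int\kappa_*(t)(e^{-z\lambda}-e^{-\lambda})\,dt=-i\lambda\int K_*(t)e^{-z\lambda}\,dt.
\]
Since $1-P$ has symbol $\lambda/(1+\lambda)$, it follows that
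\begin{equation}\label{factor}
\int\kappa_*(t)(e^{-zL}-e^{-L})\,dt=(1-P)\Big[\int(\kappa_*-iK_*)(t)\,e^{-zL}dt-e^{-L}\int\kappa_*\Big].
\end{equation}
When $\kappa_*=\kappa$ we write $K$ for $K_*$. Then
\begin{equation}\label{K}
|K(t)|\le4|\kappa(t)|.
\end{equation}
Indeed, $\kappa=-z\kappa'/(at)$, so for $t>0$ we have
\[
K(t)=\frac{z\kappa(t)}{at}-\int_t^\infty\frac{\kappa(r)}{ar^2}\,dr.
\]
As $|\kappa|$ is decreasing on $(0,\infty)$, this gives $|K(t)|\le3|\kappa(t)|$ for $t\ge a^{-1/2}$. The bound for smaller $t$ follows by integrating $\kappa$ over $[t,a^{-1/2}]$. Negative $t$ is symmetric.

\section{A proof of Theorem \ref{main}}\label{s:main}

If $\alpha'>\alpha$, then $m^{\alpha'}$ is an average of dilates of $m^\alpha$ against a probability measure, by the Beta integral. So the norm is nonincreasing in $\alpha$, and we may assume that
\[
\alpha=\alpha(p)+\epsilon,\qquad\epsilon:=\frac{20\log\log n}{\log n}.
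\]
Throughout, $n$ is large. It suffices to show that for all $\phi,\psi$ as above,
\[
I:=\re\int(m(L)f_\sigma)g_\sigma\le1.
\]

\subsection{The case $\alpha\le\log^2n$}
Here $\sigma\le3n^{-1}\log^2n$ and $\sqrt a\lesssim\log n$. We compare $I$ with its counterpart on $L^2$. We have
\[
1-e^{-L}=(1-P)\Big(1-e^{-L}+\int_0^1e^{-rL}dr\Big).
\]
Combining this with \eqref{subord} and \eqref{factor}, we get
\[
1-m(L)=(1-P)S,\qquad S:=1+\int_0^1e^{-rL}dr-\int(\kappa-iK)(t)\,e^{-zL}dt.
\]
Let $R_0=\sqrt n$. Write $S=S_0+\sum_RS_R$, where $R$ runs over $2^jR_0$, $j\ge0$, and $S_R$ is the part with $R<|t|\le2R$.

By \eqref{K}, the measure defining $S_0$ has mass $O(\log^2n)$. It is supported in $|z|\le2R_0$. If $|s|\le1/(2R_0)$, then by \eqref{sector} each operator $e^{-zL}$ in $S_0$ is a contraction on $L^q$, where $1-2/q=|\re s|$. Lemma \ref{pert}, for this exponent and with $\rho=R=2R_0$, gives $|\cB(S_0,s)|\lesssim\cD\log^2n$ on that disc. By the Schwarz lemma,
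\[
|\cB(S_0,\sigma)-\cB(S_0,0)|\lesssim\sigma R_0\cD\log^2n\lesssim n^{-1/2}\cD\log^4n.
\]
For $S_R$ we apply Lemma \ref{pert} at $s=\sigma$ and at $s=0$, with both radii equal to $3R$. Since $n^{3\sigma}\lesssim1$ and $\sigma\le\epsilon/2$, the bounds \eqref{dyadic} give
\[
\sum_R\big(|\cB(S_R,\sigma)|+|\cB(S_R,0)|\big)\lesssim\cD\log n\sum_RR^{-\epsilon/2}\log R\lesssim n^{-\epsilon/4}\cD\log^3n=\frac\cD{\log^2n}.
\]
So $\cB(S,\sigma)=\cB(S,0)+O(\cD/\log^2n)$. By Lemma \ref{elem}(2),
\begin{align*}
I=\re\int f_\sigma g_\sigma-\re\cB(S,\sigma)&\le1-\tfrac12\|\phi-\psi\|_2^2-\re\cB(S,0)+C\cD/\log^2n\\
&=\re\langle m(L)\phi,\psi\rangle+C\cD/\log^2n.
\end{align*}
Finally, Lemma \ref{elem}(1) applies to $m$ with $\theta=\alpha/a\ge\epsilon/2$. We conclude that
\[
I\le1-\frac{\epsilon\cD}{12}+\frac{C\cD}{\log^2n}\le1.
\]

\subsection{The case $\alpha>\log^2n$}
Here $\beta=\alpha+\frac12-\epsilon$, so $\alpha\le\beta\le a\le n$. Moreover
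\begin{equation}\label{big}
\beta/p\ge\tfrac14\log^2n.
\end{equation}
This is clear if $p\le4$. If $p\ge4$, it follows from $\beta\ge n/4$ and $p\le n/\log^2n$.

This time we compare $m(L)$ with $e^{-L}$. Put $\Phi(z)=\int(e^{-zL}f_\sigma)g_\sigma$ and $Q=1-\re\Phi(1)$. We apply Lemma \ref{elem}(2) to the translates of $\phi$, average against $\gamma_1$, and then use Lemma \ref{elem}(1). This gives
\begin{equation}\label{QD}
Q\ge\frac1p\big(1-\re\langle e^{-L}\phi,\psi\rangle\big)\ge\frac\cD{6p}\ge\frac\cD n.
\end{equation}
By \eqref{subord},
\[
I=1-Q+\re\int\kappa(t)\big(\Phi(z)-\Phi(1)\big)dt.
\]
So it suffices to show that the last integral is at most $Q$ in modulus.

Let $t_0=1/(2\sqrt p)$. The sector \eqref{sector} contains the disc of radius $2t_0$ about $1$, so $1-\Phi$ has nonnegative real part there. Carath\'eodory's inequality gives $|\Phi(z)-\Phi(1)|\le4\sqrt p\,|t|\,Q$ for $|t|\le t_0$. Since $\int_{|t|\le1}|t\kappa(t)|\,dt\lesssim a^{-1/2}$, the range $|t|\le t_0$ contributes $O(\sqrt{p/a}\,Q)$. By \eqref{big}, this is $O(Q/\log n)$.

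The range $|t|>t_0$ contributes $\cB(S,\sigma)$, where $S$ is now the bracket in \eqref{factor} for $\kappa_*=\kappa1_{|t|>t_0}$. Here $K_*=K$ for $|t|>t_0$, $K_*=K(\pm t_0)$ for $|t|\le t_0$, and $\int\kappa_*=K(t_0)-K(-t_0)$. We split $S=S_0+\sum_RS_R$ as before, but with $R_0=n^{14/\epsilon}$. Note that $\log R_0\le\log^2n/\log\log n$.

By Lemma \ref{gain}, for $|t|\ge t_0$ we have
\[
|\kappa(t)|\max\{1,\|e^{-zL}\|_{p\to p}\}\lesssim\sqrt n\,e^{-\beta/(10p)}.
\]
Together with \eqref{K} and \eqref{sector}, this bounds both $\|S_0\|_{p\to p}$ and the mass of the measure defining $S_0$ by $C\sqrt n\,R_0e^{-\beta/(10p)}$. Lemma \ref{pert} with $\rho=R=2R_0$, and \eqref{big}, give
\[
|\cB(S_0,\sigma)|\lesssim n^4R_0^2\,e^{-(\log^2n)/40}\,\cD\le n^{-2}\cD.
\]
For $S_R$ we use Lemma \ref{pert} with outer radius $3R$ and $\rho=R^{\epsilon/2}\ge9$. Since $\beta+2-\alpha\le5/2$ and $\beta\epsilon$ is large,
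\[
R^{-\alpha}(3R/\rho)^{\beta+2}\le R^{5/2}\rho^{-\beta/2}=R^{5/2-\beta\epsilon/4}\le R^{-\epsilon}.
\]
So by \eqref{dyadic},
\[
\sum_R|\cB(S_R,\sigma)|\lesssim n^4\cD\sum_RR^{-\epsilon/2}\log R\lesssim n^{-3}\cD\log^3n.
\]
In view of \eqref{QD}, the range $|t|>t_0$ contributes $O(Q/n)$. Hence $I\le1-Q+CQ/\log n\le1$. This completes the proof of Theorem \ref{main}.

\section{Appendix: lower bounds}

We prove Proposition \ref{sharp}. Let $j_\nu(x)=\sqrt xJ_\nu(x)$, where $J_\nu$ is the Bessel function and $2\le\nu\le n$. Hankel's expansion with Olver's error bound \cite[Chapter 7, Section 13]{Olv} gives, for a phase $\vartheta=\vartheta(\nu)$,
\begin{equation}\label{hankel}
j_\nu(x)=\sqrt{2/\pi}\,\re\Big[e^{i(x-\vartheta)}\Big(1+i\frac{4\nu^2-1}{8x}\Big)\Big]+O(n^5x^{-2})
\end{equation}
for $x\ge n^2$. As $|J_\nu|\le1$, it holds for all $x>0$. The recurrence relations also give $|j_\nu|+|j_\nu'|+|j_\nu''|\lesssim n$.

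(1) Let $j=j_{n/2-1}$ and $p=p_n$. The multiplier $|\xi|^2m^\alpha=m^\alpha-m^{\alpha+1}$ has at most twice the norm of $m^\alpha$. For radial functions $|x|^{-(n-1)/2}g(|x|)$, the $L^p(\R^n)$ norm is a fixed multiple of $\|g\|_{L^p(dr/r)}$. After a dilation, the multiplier acts on $g$ by the kernel
\[
k(s,r)=\int_0^1(1-\xi)^\alpha\,h_s(\xi)\,j(r\xi)\,d\xi,\qquad h_s(\xi):=\xi^2(1+\xi)^\alpha j(s\xi).
\]
For $s\ge1$ we have $\|h_s\|_{C^2}\lesssim ns^2$. Insert \eqref{hankel} for $j(r\xi)$. Its second term, after one integration by parts, and its error term contribute $O(n^6s^2r^{-2})$. In its first term we isolate the contribution of the endpoint $\xi=1$, and integrate the rest by parts twice. For $r,s\ge1$ this gives
\[
k(s,r)=b\,j(s)\,r^{-1-\alpha}\cos(r-\vartheta')+O(n^6s^2r^{-2}),
\]
where $b\simeq1$ and $\vartheta'$ do not depend on $r,s$. Take $\rho=n^6e^{1/\alpha}$ and $g(r)=\cos(r-\vartheta')1_{[\rho^{10},\rho^{11}]}(r)$. For $\rho\le s\le\rho^2$,
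\[
\int k(s,r)g(r)\,dr=Bj(s)+O(\rho^{-5}),\qquad B\gtrsim\rho^{-10\alpha}/\alpha\ge\rho^{-5/2}.
\]
In $L^p(dr/r)$, both $g$ and $j1_{[\rho,\rho^2]}$ have norm comparable to $(\log\rho)^{1/p}$. So the operator norm is at least $cB\gtrsim n^{-60\alpha}/\alpha$.

(2) Let $k$ be the kernel of $(1+\Delta)_+^\alpha$, with $\alpha=n/2-3/8$. By the classical formula for this kernel and \eqref{hankel},
\[
\int_{n^3\le|x|\le2n^3}|k|=\frac{2^{\alpha+1-n/2}\Gamma(\alpha+1)}{\Gamma(n/2)}\int_{n^3}^{2n^3}|j_{n/2+\alpha}(r)|\,r^{-9/8}\,dr\simeq n^{5/8}n^{-3/8}=n^{1/4}.
\]
Let $f$ be the uniform probability density on $B(0,1/n)$. Bernstein's inequality and Theorem \ref{free} give $\|k*f-k\|_1\le\|k\|_1/n\lesssim1$. By H\"older's inequality on $B(0,2n^3)$,
\[
\frac{\|k*f\|_{p'}}{\|f\|_{p'}}\gtrsim n^{1/4}\Big(\frac{|B(0,1/n)|}{|B(0,2n^3)|}\Big)^{1/p}=n^{1/4}(2n^4)^{-n/p}\gtrsim n^{1/20}
\]
when $p\ge20n$. \qed

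\begin{thebibliography}{99}

\bibitem{Al} S.~Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003), 1--35.

\bibitem{AG} D.~H. Armitage and S.~J. Gardiner, \emph{Classical Potential Theory}, Springer, 2001.

\bibitem{Ar} B.~Arsovski, \emph{The $p$-adic Kakeya conjecture}, J. Amer. Math. Soc. 37 (2024), 69--80.

\bibitem{BT1} E.~Bedford and B.~A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.

\bibitem{BT2} E.~Bedford and B.~A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1--40.

\bibitem{Bl} Z.~B\l ocki, \emph{Estimates for the complex Monge-Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993), 151--157.

\bibitem{CaSe} A.~Carbery and A.~Seeger, \emph{Mollified disc multipliers}, arXiv:2609.32919.

\bibitem{CS} L.~Carleson and P.~Sj\"olin, \emph{Oscillatory integrals and a multiplier problem for the disc}, Studia Math. 44 (1972), 287--299.

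\bibitem{Dav} E.~B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.

\bibitem{Fef} C.~Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971), 330--336.

\bibitem{GOWWZ} S.~Guo, C.~Oh, H.~Wang, S.~Wu and R.~Zhang, \emph{The Bochner-Riesz problem: an old approach revisited}, arXiv:2104.11188.

\bibitem{GHI} L.~Guth, J.~Hickman and M.~Iliopoulou, \emph{Sharp estimates for oscillatory integral operators via polynomial partitioning}, Acta Math. 223 (2019), 251--376.

\bibitem{Herz} C.~S. Herz, \emph{On the mean inversion of Fourier and Hankel transforms}, Proc. Nat. Acad. Sci. U.S.A. 40 (1954), 996--999.

\bibitem{LP} V.~A. Liskevich and M.~A. Perel'muter, \emph{Analyticity of submarkovian semigroups}, Proc. Amer. Math. Soc. 123 (1995), 1097--1104.

\bibitem{MZ} X.-N. Ma and J.~Zhu, \emph{The Dirichlet problem for quaternionic Monge-Amp\`ere equations on flat quaternionic quotients}, arXiv:2611.03214.

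\bibitem{Mor} T.~Moreira, \emph{Refinements on the Restriction and Kakeya problems range in $\R^4$}, arXiv:2610.06181.

\bibitem{Olv} F.~W.~J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{OAI3} OpenAI, \emph{Bochner-Riesz multipliers in three dimensions}, preprint, September 2026.

\bibitem{OAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, manuscript, October 25, 2026.

\bibitem{Sogge} C.~D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991), 349--376.

\bibitem{SS} E.~M. Stein and J.-O. Str\"omberg, \emph{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

\bibitem{Tem} F.~Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.

\bibitem{WW} H.~Wang and S.~Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

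\bibitem{XW} X.~Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

\bibitem{Wei} F.~B. Weissler, \emph{Two-point inequalities, the Hermite semigroup, and the Gauss-Weierstrass semigroup}, J. Funct. Anal. 32 (1979), 102--121.

\end{thebibliography}

\end{document}
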